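\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\FM}{\mathbf{FM}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Fock-space localization at arbitrary disorder]
{Fock-space localization for hard-core particles\\ at arbitrary disorder and any fixed energy}
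\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider hard-core particles on the one-dimensional lattice with a nearest-neighbor
interaction and a random potential, that is, the random-field XXZ chain. Whenever the vacuum is
a gapped ground state, and in particular throughout the Ising phase, we prove that the
eigenfunction correlator decays exponentially in every bounded energy interval and at every
positive disorder strength. The constants do not depend on the particle number. For a fixed
number of particles, dynamical localization follows at all energies and for every interaction
strength. The proof is an induction on the energy. Its central step constructs a periodic
potential, with values in the support of the disorder, for which the interacting system has a
spectral gap at a prescribed energy.
\end{abstract}

\maketitle

\section{Introduction}

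On the line, an arbitrarily weak random potential localizes a single particle at all energies
\cite{GMP,KS}. For interacting particles, the available proofs rely on a small parameter. The
multi-particle theories \cite{AW09,CS09} treat a fixed number of particles in regimes such as
strong disorder or weak interaction; for the latter in one dimension see also \cite{Ek}. Bounds
that are uniform in the particle number were found for attractive hard-core particles by Beaud
and Warzel \cite{BW} and by Elgart, Klein and Stolz \cite{EKS}. They hold at strong disorder or
strong attraction, below the energy at which a cluster can break in two. Elgart and Klein then
reached every fixed energy interval, first in finite volume \cite{EK1} and later in infinite
volume \cite{EK2,EK3}. In their normalization, the anisotropy $\Delta$ and the disorder
$\lambda$ must satisfy $\lambda\Delta^2\geqslant D$, with a threshold $D$ that depends on the
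interval.

It was suggested in \cite[Remark~6]{BW} that a single cluster should remain localized at weak
disorder. We prove this, and we prove it for any bounded number of clusters: localization holds
in every fixed energy interval, for all $\Delta>1$ and all $\lambda>0$. We are not aware of an
earlier proof at arbitrary disorder and interaction even for two particles.

\subsection{Model and assumptions}

For $\Lambda\subset\Z$ and $n\geqslant1$, let $\cX^n_\Lambda$ be the set of configurations
$\x=\{x_1<\dots<x_n\}\subset\Lambda$. We write
\[
 d(\x,\y):=\sum_j|x_j-y_j|,\qquad d_\infty(\x,\y):=\max_j|x_j-y_j|,\qquad \diam\x:=x_n-x_1,
\]
and $[\x]_r$ for the set of sites within distance $r$ of $\x$. A \emph{cluster} of $\x$ is a
maximal run of consecutive occupied sites. Let $U(\x)$ be the number of clusters, and let $\cC_k$
be the set of $\x\in\cX^n_\Lambda$ with $U(\x)\leqslant k$. The projection onto configurations
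containing the site $\alpha$ is $\cN_\alpha$. As in \cite{BW}, the Hamiltonian on
$\ell^2(\cX_\Lambda^n)$ is
\begin{equation}\label{eq:H}
 H_\Lambda:=-A+2g\,U+\lambda V,\qquad V:=\sum_{\alpha\in\Lambda}\omega_\alpha\cN_\alpha ,
\end{equation}
where $A(\x,\y)=1$ if $d(\x,\y)=1$ and $A(\x,\y)=0$ otherwise. Here $g\in\R$ and $\lambda>0$.
Our assumptions are:
\begin{itemize}
\item[\textbf{A1}] The variables $\omega_\alpha$, $\alpha\in\Z$, are independent and identically
distributed.
\item[\textbf{A2}] They have a bounded density with compact support in $[0,\infty)$. The extreme
points of the support are denoted by $\omega_{\min}$ and $\omega_{\max}$.
\item[\textbf{A3}] $\gamma:=2(g-1)+\lambda\omega_{\min}>0$.
\end{itemize}
The first two are those of \cite{BW}. The third is automatic in the range $g>1$ studied there.
The number $\gamma$ is the bottom of the one-particle spectrum on $\Z$, and it bounds the energy
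of each cluster from below. Indeed, $\x$ has at most $2U(\x)$ neighbors, so that
$A\leqslant 2U$. Since also $U\leqslant n$,
\begin{equation}\label{eq:threshold}
 H_\Lambda\geqslant\gamma U+\lambda(V-n\omega_{\min})\geqslant\gamma U .
\end{equation}
Thus \textbf{A3} says precisely that the vacuum is separated by a gap from all states with
particles.

\subsection{Main result}

For finite $\Lambda$ the spectrum of $H_\Lambda$ is almost surely simple. (The discriminant of
the characteristic polynomial is a polynomial in $\omega$, and it is nonzero at
$\omega_\alpha=t2^\alpha$ for large $t$.) With normalized eigenfunctions $\Phi_E$, the
eigenfunction correlator is therefore
\[
 Q^{(n)}_\Lambda(\x,\y,I)=\sum_{E\in\sigma(H_\Lambda)\cap I}|\Phi_E(\x)|\,|\Phi_E(\y)|\leqslant 1 .
\]
Its decay will be measured by
\[
 \overline d_k(\x,\y):=\min_{\w,\w'\in\cC_k}\bigl\{d(\x,\w)+d_\infty(\w,\w')+d(\w',\y)\bigr\}
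 \geqslant d_\infty(\x,\y).
\]

\begin{theorem}\label{thm:main}
Assume \textbf{A1}--\textbf{A3}, with $\lambda>0$ arbitrary. Let $k\in\N$ and let
$I\subset[0,(k+1)\gamma)$ be a compact interval. There are $C,\mu\in(0,\infty)$ such that for all
$n\geqslant1$, all finite intervals $\Lambda\subset\Z$ and all $\x,\y\in\cX_\Lambda^n$,
\begin{equation}\label{eq:main}
 \E\bigl[Q^{(n)}_\Lambda(\x,\y,I)\bigr]\leqslant C\,e^{-\mu n}\,e^{-\mu\overline d_k(\x,\y)} .
\end{equation}
\end{theorem}

The proof raises the energy in steps of $\gamma$. If a configuration consists of two distant
parts, each part has at least $\gamma$ less energy than the whole, and the induction hypothesis
applies (Section~\ref{sec:split}). The particles can therefore only travel together, which is a
one-dimensional problem. In Section~\ref{sec:gap} we block this motion by a periodic potential
with a spectral gap at the given energy. The random potential imitates the periodic one on rare
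intervals, and these barriers start a doubling argument for the Green function
(Section~\ref{sec:FM}). Section~\ref{sec:EC} passes to eigenfunction correlators.

\medskip\noindent Some comments are in order.
\begin{enumerate}[leftmargin=2em]
\item For $k=1$, $\overline d_1$ is the function $\overline d$ of \cite{BW}, and
$e^{-\mu\overline d_1}$ is at most the function $F_\mu$ used there. Hence the bound of
\cite[Theorem~1.3]{BW} holds, with some $\mu>0$, for every $g>1$, every $\lambda>0$ and every
compact $I\subset[0,4(g-1))$.
\item The Hausdorff distance, which appears in \cite{AW09,EK2}, does not detect the transfer of
a particle between two distant occupied regions. The distance $d_\infty$ does. For fixed $n$ and
strong disorder, decay in such a distance was proved in \cite{CS14} for a more restricted class
of distributions.
\item Rare barriers go back to Simon and Spencer \cite{SS}. Barriers made of periodic potentials
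were used for one-particle operators by Jak\v si\'c and Molchanov \cite{JM}, and recently in
\cite{JS,AQ}. There the gap opens in first-order perturbation theory. For a bound state of
several particles we cannot exclude that the relevant matrix elements vanish, and
Section~\ref{sec:gap} uses a different argument. Its preparatory step is related to the use of
thin spectra for separable operators in \cite{DFG}. The treatment of broken-up configurations
and the doubling argument adapt the scheme of \cite{AW09}.
\item The constants in \eqref{eq:main} are not explicit, because the barriers come from a
minimality argument. The theorem says nothing about energies proportional to the volume, and so
does not address many-body localization at positive energy density. We also leave open whether
the bound is uniform in $n$ in the gapless case $\gamma=0$.
\end{enumerate}

For a fixed number of particles, neither \textbf{A3} nor the energy cutoff is needed.

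\begin{corollary}\label{cor:fixed}
Assume \textbf{A1}--\textbf{A2}. For every $g\in\R$, $\lambda>0$ and $n\geqslant1$ there are
$C,\mu\in(0,\infty)$ such that on $\ell^2(\cX^n_\Z)$
\[
 \E\Bigl[\sup_{t\in\R}|\langle\delta_\x,e^{-itH_\Z}\delta_\y\rangle|\Bigr]\leqslant Ce^{-\mu d(\x,\y)},
\]
and $H_\Z$ almost surely has pure point spectrum.
\end{corollary}

\begin{proof}
Adding a constant to all $\omega_\alpha$ only shifts the $n$-particle spectrum, so we may assume
\textbf{A3}. Choose $I$ containing the spectra of all $H_\Lambda$, and use
$d\leqslant nd_\infty\leqslant n\overline d_k$ in \eqref{eq:main}. Finite-volume correlator
bounds of this form imply both claims; see \cite{AW09} and \cite[Ch.~7]{AWbook}.
\end{proof}

\subsection{Consequence for the XXZ spin chain}

When down spins are read as particles, the direct sum $\mathbf H_\Lambda$ of the operators
\eqref{eq:H} over $n\geqslant0$ is $2g$ times the random-field XXZ Hamiltonian with anisotropy
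$\Delta=g$ and droplet boundary conditions \cite[Proposition~1.5]{BW}. Theorem~\ref{thm:main}
yields the quasi-locality estimate of \cite{EK1} without any condition on $\lambda\Delta^2$.

\begin{corollary}\label{cor:XXZ}
In the setting of Theorem~\ref{thm:main}, let $\Pi_{a,r}$ project onto the configurations with no
particle within distance $r$ of $a\in\Lambda$. There are $C,\mu\in(0,\infty)$, independent of
$\Lambda$, $a$ and $r$, such that
\[
 \E\Bigl[\sup_{|f|\leqslant\one_I}\|\cN_a f(\mathbf H_\Lambda)\Pi_{a,r}\|\Bigr]
 \leqslant C|\Lambda|^{4k}e^{-\mu r}.
\]
\end{corollary}

The proof is at the end of Section~\ref{sec:EC}.

\section{Configurations that have broken up}\label{sec:split}

From now on $\lambda$ is absorbed into $\omega$, which then takes values in
$[\omega_-,\omega_+]:=[\lambda\omega_{\min},\lambda\omega_{\max}]$. We write
$G_\Lambda(\x,\y;E)$ for the kernel of $(H_\Lambda-E)^{-1}$, and often omit $E$. For finite
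$\Lambda$ and fixed real $E$ it exists almost surely and is symmetric in $\x,\y$.

We will condition the potential on long intervals, so the induction has to cover more than
identically distributed variables. A \emph{law} is a product measure
$\nu=\bigotimes_{\alpha\in\Z}\nu_\alpha$ whose factors have bounded densities supported in
$[\omega_-,\omega_+]$. Given a finite set $\mathcal M$ of such factors and $P\in\N$, the
\emph{class} $\mathcal L(\mathcal M,P)$ consists of the laws with the following property: $\Z$
splits into at most $P$ intervals, on each of which $(\nu_\alpha)$ agrees with an
$\mathcal M$-valued sequence of period at most $P$. The statement to be proved by induction is:

\medskip\noindent
$\FM(E_0)$: \emph{For every class there are $C,\mu\in(0,\infty)$ such that}
\[
 \E\bigl[|G_\Lambda(\x,\y;E)|^{1/2}\bigr]\leqslant C^ne^{-\mu d_\infty(\x,\y)}
\]
\emph{for all laws in the class, all $n\geqslant1$, finite $\Lambda\subset\Z$,
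$\x,\y\in\cX_\Lambda^n$ and $E\leqslant E_0$.}

\medskip
Constants may change from line to line. They depend on $g$, $E_0$ and the class, but not on $n$
unless $n$ has been fixed. By Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:apriori}
 \E\bigl[|G_\Lambda(\x,\y;E)|^s\bigr]\leqslant C_s\qquad(0<s<1).
\end{equation}
By H\"older's inequality, a bound of the form $C^ne^{-\mu\rho}$ for one exponent $s\in(0,1)$
therefore implies such a bound for every other exponent. The factor $C^n$ will be removed only
at the very end. Until then it permits the crude counting bounds
\begin{equation}\label{eq:count}
 \binom{l}{n}\leqslant\varepsilon^{-n}e^{\varepsilon l}\quad(\varepsilon>0),\qquad
 \sum_{\w\in\cX^n_\Z}e^{-\kappa d(\x,\w)}\leqslant\coth^n(\kappa/2).
\end{equation}
This section is devoted to the following estimate.

\begin{theorem}\label{thm:split}
Assume $\FM(E_0-\gamma)$. For every class there are $C,\mu\in(0,\infty)$ such that for all laws
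in the class, all $n$, finite $\Lambda$, $\x,\y\in\cX^n_\Lambda$ and $E\leqslant E_0$,
\[
 \E\bigl[|G_\Lambda(\x,\y;E)|^{1/2}\bigr]\leqslant
 C^n\exp\bigl(-\mu\min\{\diam\x,\,d_\infty(\x,\y)\}\bigr).
\]
\end{theorem}

We first record two identities. Let $\x\subset\Lambda'\subset\Lambda$ with $\Lambda'$ finite. The
\emph{sector} of $\x$ consists of the configurations with as many particles as $\x$ in each
connected component of $\Lambda'$. It spans an invariant subspace of $H_{\Lambda'}$. If $E$ is
not an eigenvalue on this subspace and $(H_\Lambda-E)\varphi=f$, then
\begin{equation}\label{eq:GRE}
 \varphi(\x)=\sum_\bu G_{\Lambda'}(\x,\bu)f(\bu)+\sum_{(\bu,\bu')}G_{\Lambda'}(\x,\bu)\varphi(\bu').
\end{equation}
Here $\bu$ runs over the sector, and $\bu'\subset\Lambda$ over the at most $2n$ neighbors of
$\bu$ that are not contained in $\Lambda'$. If $\Lambda'=\Lambda\cap[\x]_r$, every $\bu$ in the
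second sum satisfies $d_\infty(\x,\bu)\geqslant r$.

Next, let $\Lambda'=\Lambda_1\cup\Lambda_2$ with $\dist(\Lambda_1,\Lambda_2)\geqslant2$, and
suppose that both parts $\x^i=\x\cap\Lambda_i$ are nonempty. For $\bu$ in the sector of $\x$,
\begin{equation}\label{eq:tensor}
 G_{\Lambda'}(\x,\bu;E)=\sum_j\phi_j(\x^2)\phi_j(\bu^2)\,G_{\Lambda_1}(\x^1,\bu^1;E-e_j),
\end{equation}
where $(\phi_j)$ is a real orthonormal eigenbasis of $H_{\Lambda_2}$ on the sector of $\x^2$. Its
eigenvalues satisfy $e_j\geqslant\gamma$ by \eqref{eq:threshold}.

We also need a Combes--Thomas bound that is uniform in $n$. Bounds of this type, and the operator
$\widetilde H$ below, were used in \cite{BW,EKS,EK1}.

\begin{lemma}\label{lem:CT}
Let $E_0<E_1$ and $E_1\geqslant0$. Let $\Lambda$ be finite, and let $H'$ be the sum of
$H_\Lambda$ and a nonnegative multiplication operator, with $H'\geqslant E_1$. There are
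$C,\kappa>0$, depending only on $\gamma,E_0,E_1$, such that for $E\leqslant E_0$ and
$S\subset\cX^n_\Lambda$,
\[
 \|\one_S(H'-E)^{-1}\delta_\y\|\leqslant Ce^{-\kappa d(S,\y)} .
\]
\end{lemma}

\begin{proof}
Put $F=d(\cdot,\y)$ and $\varepsilon=2(\cosh\kappa-1)/\gamma$. Since $F$ changes by $\pm1$
between neighbors and $A\leqslant2U\leqslant2H'/\gamma$,
\[
 \operatorname{Re}\,e^{\kappa F}(H'-E)e^{-\kappa F}=H'-(\cosh\kappa-1)A-E
 \geqslant(1-\varepsilon)E_1-E_0\geqslant\tfrac12(E_1-E_0)
\]
for small $\kappa$. Hence $\|e^{\kappa F}(H'-E)^{-1}e^{-\kappa F}\|\leqslant2/(E_1-E_0)$.
\end{proof}

If $E_0<(k+1)\gamma$, then by \eqref{eq:threshold} the lemma applies to
\begin{equation}\label{eq:Htilde}
 \widetilde H:=H_\Lambda+k\gamma\one_{\cC_k}\geqslant(k+1)\gamma,\qquad
 \widetilde G:=(\widetilde H-E)^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Fix $k\geqslant1$ with $E_0<(k+1)\gamma$ and put
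$\rho=\rho(\x,\y)=\min\{\diam\x,d_\infty(\x,\y)\}$.

Suppose first that $\x\in\cC_k$. If $\rho<16kn$, then \eqref{eq:apriori} suffices. Otherwise let
$r=\lfloor\rho/(8k)\rfloor$. Two consecutive particles of $\x$ are at distance at least
$(\rho-n)/k\geqslant2r+2$. Hence $\Lambda'=\Lambda\cap[\x]_r$ splits into a left and a right
part as required for \eqref{eq:tensor}. It carries at most $\dd:=\binom{n+2kr}{n}$
configurations.

If $\bu$ lies in the sector of $\x$ and $d_\infty(\x,\bu)\geqslant r$, we can label the two
parts so that $d_\infty(\x^1,\bu^1)\geqslant r$. Condition on the potential in $\Lambda_2$ and
apply $\FM(E_0-\gamma)$ to each term of \eqref{eq:tensor}. This gives
$\E|G_{\Lambda'}(\x,\bu)|^{1/2}\leqslant\dd\,C^ne^{-\mu r}$. Now use \eqref{eq:GRE} with
$f=\delta_\y$, the Cauchy--Schwarz inequality and \eqref{eq:apriori}:
\[
 \E|G_\Lambda(\x,\y)|^{1/4}\leqslant C(1+2n\dd)\bigl(\dd\,C^ne^{-\mu r}\bigr)^{1/2}.
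\]
By \eqref{eq:count} with small $\varepsilon$, the claim follows for $\x\in\cC_k$.

For general $\x$, the identity
$G_\Lambda=\widetilde G+k\gamma\,\widetilde G\one_{\cC_k}G_\Lambda$ and Lemma~\ref{lem:CT} give
\[
 \E|G_\Lambda(\x,\y)|^{1/2}\leqslant Ce^{-\kappa d(\x,\y)/2}
 +C^n\sum_{\w\in\cC_k}e^{-\kappa d(\x,\w)/2}e^{-\mu\rho(\w,\y)} .
\]
We may assume $\mu\leqslant\kappa/4$. Since $\rho(\w,\y)\geqslant\rho(\x,\y)-d(\x,\w)$, the
second bound in \eqref{eq:count} finishes the proof.
\end{proof}

\section{Opening a spectral gap}\label{sec:gap}

In this section $n$ and $E$ are fixed. For a bounded deterministic potential $W:\Z\to\R$ we write
$H=H(W)$ for the $n$-particle Hamiltonian on $\Z$, and $H_+$ for the one on
$\Z_+=\{1,2,\dots\}$. Given a periodic law $\nu$, we call $W$ \emph{admissible} if
$W(\alpha)\in\supp\nu_\alpha$ for all $\alpha$. All periods below are multiples of the period
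of $\nu$.

\begin{theorem}\label{thm:gap}
Assume $\FM(E_0-\gamma)$ and let $E\leqslant E_0$. For every periodic law there is an admissible
periodic potential $W$ with $E\notin\sigma(H(W))$.
\end{theorem}

We first find a periodic potential in which the particles cannot separate, so that only finitely
many Bloch waves exist at energy $E$. We then show that their number, if positive, can be
lowered.

We will use the standard Combes--Thomas estimate in the following form. If $T$ is a bounded
invertible operator on $\ell^2(\cX^n_\Z)$ with $T(\x,\y)=0$ for $d(\x,\y)>1$, then
\begin{equation}\label{eq:CTstd}
 |T^{-1}(\x,\y)|\leqslant Ce^{-\kappa d(\x,\y)},
\end{equation}
where $C,\kappa>0$ depend only on $n$ and on bounds for $\|T\|$ and $\|T^{-1}\|$. (Conjugation by
$e^{\kappa d(\cdot,\y)}$ changes $T$ by $O(\kappa)$ in norm.)

\subsection{Confinement}

We call $W$ \emph{confining} if there are $r_0,c_0>0$ such that
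\begin{equation}\label{eq:conf}
 \|(H-E)\varphi\|\geqslant c_0\|\varphi\|\quad\text{for all $\varphi\in\ell^2$ supported in }\{\diam\x>r_0\},
\end{equation}
and the same holds for $H_+$. This property persists under uniformly small changes of $W$.

\begin{lemma}\label{lem:conf}
In the setting of Theorem~\ref{thm:gap} there is an admissible periodic confining potential.
\end{lemma}

\begin{proof}
Let $r$ be large and let $p$ be the smallest period of $\nu$ with $p\geqslant n(2r+1)$. Sample
$\omega_0,\dots,\omega_{p-1}$ from $\nu$ and let $W$ be their $p$-periodic extension. On every
interval of at most $p$ sites, $W$ is distributed according to $\nu$.

For $\Lambda\in\{\Z,\Z_+\}$ and $\x\in\cX_\Lambda^n$, let $H_\x$ be the restriction of
$H_{\Lambda\cap[\x]_r}$ to the sector of $\x$. Each component of $\Lambda\cap[\x]_r$ has at most
$p$ sites and contains a particle. By periodicity, $H_\x$ is determined by the position modulo
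$p$, the length and the particle number of each component. So only polynomially many (in $r$)
different matrices $H_\x$ occur, each of size at most $p^n$.

Take $\mu$ from $\FM(E_0-\gamma)$ and put $\delta=e^{-\mu r/8}$. Let
$I'=[E-C_n-1,E_0-\gamma]$, where $C_n$ bounds the norm of all Hamiltonians with at most $n$
particles. With probability tending to one as $r\to\infty$:
\begin{enumerate}[label=(\alph*)]
\item $\dist(E,\sigma(H_\x))\geqslant\delta$ for all $\x$ and both choices of $\Lambda$;
\item $\int_{I'}|G_{\Lambda_1}(\w,\w';E')|^{1/2}\,dE'\leqslant\delta^4$ for all intervals
$\Lambda_1$ of at most $p$ sites and all $\w,\w'\subset\Lambda_1$ with at most $n$ particles and
$d_\infty(\w,\w')\geqslant r$.
\end{enumerate}
Indeed, (a) follows from Lemma~\ref{lem:wegner}, which does not require the components to be
independent, and (b) from Markov's inequality. In both cases the union bound has polynomially
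many terms. Fix an admissible $W$ with these properties.

Let $\diam\x>p$, so that $\Lambda\cap[\x]_r$ has at least two components. If $\bu$ lies in the
sector of $\x$ and $d_\infty(\x,\bu)\geqslant r$, then $d_\infty(\x^1,\bu^1)\geqslant r$ in some
component $\Lambda_1$. Apply \eqref{eq:tensor} with this component. By (a), each energy $E-e_j$
is at distance at least $\delta$ from the spectrum of $H_{\Lambda_1}$. By (b) and
Lemma~\ref{lem:energy}, each Green function on the right of \eqref{eq:tensor} is then at most
$3\delta$ in modulus. Hence $|G_{\Lambda\cap[\x]_r}(\x,\bu)|\leqslant3\delta$.

Now let $\varphi$ be supported in $\{\diam\x>p\}$ and put $f=(H_\Lambda-E)\varphi$. By
\eqref{eq:GRE},
\[
 |\varphi(\x)|\leqslant\sum_{\bu:\,d_\infty(\x,\bu)\leqslant p+1}
 \bigl(\delta^{-1}|f(\bu)|+6n\delta|\varphi(\bu)|\bigr).
\]
Therefore $\|\varphi\|\leqslant(2p+3)^n(\delta^{-1}\|f\|+6n\delta\|\varphi\|)$. For large $r$ the
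last term can be absorbed on the left.
\end{proof}

\subsection{Channels}

Let $W$ be confining with period $p$. Put $(\tau\varphi)(\x)=\varphi(\x+p)$, where all particles
are translated by $p$. Let $H(\theta)$ be $H$ acting on functions with
$\tau\varphi=e^{i\theta}\varphi$ that are square summable on the cell $\{0\leqslant x_1<p\}$.
Viewed on $\ell^2$ of the cell, $H(\theta)$ is an entire family of bounded operators. It is
self-adjoint for real $\theta$, and $\sigma(H)=\bigcup_{\theta\in\R}\sigma(H(\theta))$.

Testing \eqref{eq:conf} on long wave packets shows that each $H(\theta)$, $\theta\in\R$,
satisfies the same inequality. The cell contains only finitely many configurations of diameter at
most $r_0$. By Weyl's criterion, the spectrum of $H(\theta)$ in $(E-c_0,E+c_0)$ is discrete. By
Rellich's theorem \cite[Ch.~VII]{Kato}, it consists locally of analytic branches with analytic
orthonormal eigenvectors. Define the \emph{number of channels}
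\[
 m(W):=\sum_{\theta\in[0,2\pi)}\dim\ker(H(\theta)-E).
\]
Our goal is to achieve $m(W)=0$. We call $W$ \emph{regular} (for the period $p$) if the following
two conditions hold.
\begin{itemize}
\item[\textbf{R1}] Every branch has nonzero slope wherever it takes the value $E$. Then $m=m(W)$
is finite. We list the crossing points with multiplicity as $\theta_1,\dots,\theta_m$, and the
signs of the slopes as $\sigma_1,\dots,\sigma_m$.
\item[\textbf{R2}] $\sum_jl_j\sigma_j\theta_j\notin2\pi\Z$ for all integers $l_j\geqslant0$ that
are not all zero.
\end{itemize}

\begin{lemma}\label{lem:generic}
Every neighborhood in $\R^p$ of an admissible confining $p$-periodic potential contains an
admissible regular one.
\end{lemma}

\begin{proof}
Fix a confining $W$ and vary the energy near $E$. The branches have countably many critical
values. Away from critical points they form countably many monotone arcs, on each of which
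$\sigma_j\theta_j$ is a strictly increasing function of the energy. Hence \textbf{R1} and
\textbf{R2} fail for at most countably many energies. Adding a constant to $W$ amounts to
shifting the energy. The irregular confining potentials form a measurable set (a projection of a
Borel set), so by Fubini's theorem they form a Lebesgue null set. On the other hand, the
admissible points of the given neighborhood have positive measure under
$\nu_0\otimes\dots\otimes\nu_{p-1}$, which is absolutely continuous.
\end{proof}

Let $W$ be regular. Let $\psi_j$ be the Bloch wave of the $j$-th crossing, so that
$(H-E)\psi_j=0$ and $\tau\psi_j=e^{i\theta_j}\psi_j$. We normalize it so that its squared norm on
the cell is the reciprocal of the absolute value of the slope. The $\psi_j$ are linearly
independent. Put
\[
 \mathcal B:=\operatorname{span}\{\psi_j\},\qquad
 D(\x,\y):=i\sum_j\sigma_j\psi_j(\x)\overline{\psi_j(\y)},\qquad
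 \ell^2_\eta:=\{\varphi:e^{-\eta x_1}\varphi\in\ell^2\}.
\]

\begin{lemma}\label{lem:floquet}
For all small $\eta>0$, the operator $H-E$ is invertible on $\ell^2_{\pm\eta}$. The kernels
$G^\pm$ of the inverses do not depend on $\eta$, are adjoint to each other, and have the form
\begin{equation}\label{eq:Gpm}
 G^+(\x,\y)=R(\x,\y)+\one_{x_1>y_1}D(\x,\y),\qquad
 G^-(\x,\y)=R(\x,\y)-\one_{x_1\leqslant y_1}D(\x,\y).
\end{equation}
For some $C,\kappa>0$,
\begin{equation}\label{eq:decay}
 |R(\x,\y)|\leqslant Ce^{-\kappa d(\x,\y)},\qquad|\psi_j(\x)|\leqslant Ce^{-\kappa\diam\x}.
\end{equation}
Every solution of $(H-E)\varphi=0$ with $|\varphi(\x)|\leqslant Ce^{\kappa|x_1|/2}$ belongs to
$\mathcal B$.
\end{lemma}

\begin{proof}
By \textbf{R1}, $(H(\theta)-E)^{-1}$ is meromorphic in a strip around the real axis, with simple
poles at the $\theta_j$ (modulo $2\pi$) and no others. The $j$-th crossing contributes the
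residue $\sigma_j|\psi_j\rangle\langle\psi_j|$. The Floquet transform on $\ell^2_{\pm\eta}$ gives
the invertibility and, for $\x,\y$ in the cell and $l\in\Z$, the formula
\[
 G^\pm(\x+lp,\y)=\frac1{2\pi}\int_{[0,2\pi]\mp i\eta p}e^{il\theta}(H(\theta)-E)^{-1}(\x,\y)\,d\theta .
\]
By the residue theorem, $G^+-G^-=D$. Fix $\eta$ and apply \eqref{eq:CTstd} to
$e^{\mp\eta x_1}(H-E)e^{\pm\eta x_1}$:
\[
 |G^\pm(\x,\y)|\leqslant Ce^{\pm\eta(x_1-y_1)}e^{-\kappa d(\x,\y)} .
\]
Setting $R=G^+$ for $x_1\leqslant y_1$ and $R=G^-$ otherwise, we obtain \eqref{eq:Gpm} and the
bound on $R$. For fixed $\y$, the last display also shows that
$|D(\x,\y)|\leqslant C_\y e^{-\kappa\diam\x}$ on the cell. The functions $D(\cdot,\y)$ span
$\mathcal B$, which gives the bound on $\psi_j$.

For the last claim let $\chi=\one_{x_1\geqslant0}$ and
$f=(H-E)\chi\varphi=-(H-E)(1-\chi)\varphi$. This function is bounded and supported in
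$\{x_1\in\{-1,0\}\}$. We have $\chi\varphi=G^+f$ and $(1-\chi)\varphi=-G^-f$, all sums being
absolutely convergent by \eqref{eq:Gpm} and \eqref{eq:decay}. Hence $\varphi=Df\in\mathcal B$.
\end{proof}

\subsection{Removing a channel}

We keep a regular $W$ and add a defect of strength $t$ at the origin. By \eqref{eq:decay}, the
vectors $v_j:=\cN_0\psi_j$ lie in $\ell^2$ and $B:=\cN_0G^+\cN_0$ is bounded on $\ell^2$.
Moreover,
\begin{equation}\label{eq:BB}
 B-B^*=i\sum_j\sigma_j|v_j\rangle\langle v_j| .
\end{equation}
For small real $t$, the transfer matrix of the defect is the $m\times m$ matrix
\[
 M_{jj'}(t):=\delta_{jj'}-i\sigma_j\langle v_j,X_tv_{j'}\rangle,\qquad X_t:=t(1+tB)^{-1}.
\]
Let $J=\operatorname{diag}(\sigma_j)$. From $X_t-X_t^*=-X_t^*(B-B^*)X_t$ and \eqref{eq:BB} one
obtains $M^*JM=J$. We split $M$ into blocks according to the signs $\sigma_j$. Then
\begin{equation}\label{eq:flux}
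 M_{++}^*M_{++}=1+M_{-+}^*M_{-+}.
\end{equation}

The next lemma says that a weak defect reflects. The reason is that $M$ is analytic in $t$, and
an infinitely strong defect is a wall, which must reflect. Continuation in the value of the
potential is familiar from the theory of random matrix products \cite{GM}. This is the step that
needs confinement for $H_+$.

\begin{lemma}\label{lem:reflect}
If $m>0$, then $M_{-+}(t)\neq0$ for all sufficiently small real $t\neq0$.
\end{lemma}

\begin{proof}
Suppose not. By analyticity, $\langle v_j,B^lv_{j'}\rangle=0$ for all $l\geqslant0$ whenever
$\sigma_j=-1$ and $\sigma_{j'}=1$. Let $\mathcal K$ be the closed span of the vectors $B^lv_{j'}$
with $\sigma_{j'}=1$. It contains the $v_j$ with $\sigma_j=1$ and is orthogonal to the others. It
is invariant under $B$, and by \eqref{eq:BB} also under $B^*$. Fix a small $\eta>0$.

\smallskip\noindent\emph{Step 1: every solution $\varphi\in\ell^2_\eta$ of $(H_+-E)\varphi=0$ lies
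in $\ell^2_{-\eta}$.}
Extend $\varphi$ by zero to $\cX^n_\Z$ and put $f=(H-E)\varphi$. Then $f\in\ell^2$ is supported in
$\{x_1=0\}$, and $\varphi=G^+f$. Since $\cN_0f=f$ and $\cN_0\varphi=0$, we have $Bf=0$. Write
$f=f_++f_-$ with $f_+\in\mathcal K$ and $f_-\perp\mathcal K$. As $\mathcal K$ reduces $B$, we get
$Bf_\pm=0$. Therefore
\[
 0=\langle f_\pm,(B-B^*)f_\pm\rangle=\pm i\sum_{j:\,\sigma_j=\pm1}|\langle v_j,f\rangle|^2 .
\]
So $Df=0$, and $\varphi=G^-f\in\ell^2_{-\eta}$.

\smallskip\noindent\emph{Step 2: $H_+-E$ has closed range on $\ell^2_{-\eta}$.}
We need to show this for $T=e^{\eta x_1}(H_+-E)e^{-\eta x_1}$ on $\ell^2(\cX^n_{\Z_+})$. If it
fails, there are unit vectors $\varphi_i$ tending weakly to zero with $T\varphi_i\to0$. Let
$\zeta$ be the continuous function that equals $0$ on $(-\infty,1]$, equals $1$ on $[2,\infty)$
and is linear in between. For $L>r_0$ put
\[
 \zeta_1=\zeta(x_1/L),\qquad\zeta_2=(1-\zeta_1)\,\zeta(\diam\x/L),\qquad\zeta_3=1-\zeta_1-\zeta_2 .
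\]
For $a=1,2$ we have $\|\zeta_a\varphi_i\|\leqslant C\|T\zeta_a\varphi_i\|$, with $C$ independent
of $L$. For $a=1$ this is the invertibility of $H-E$ on $\ell^2_{-\eta}$. For $a=2$ it is
\eqref{eq:conf} for $H_+$, since $\|T-(H_+-E)\|=O(\eta)$. The commutators $[T,\zeta_a]$ have norm
$O(1/L)$. Finally $\zeta_3\varphi_i\to0$, because $\zeta_3$ has finite support. Letting
$i\to\infty$ gives $1\leqslant C'/L$, which is false for large $L$.

\smallskip\noindent\emph{Step 3.}
Let $\psi$ be the restriction of $\psi_1$ to $\cX^n_{\Z_+}$. It lies in $\ell^2_\eta$ but not in
$\ell^2_{-\eta}$. The function $h=(H_+-E)\psi$ is supported in $\{x_1=1\}$, so
$h\in\ell^2_{-\eta}$. If $\varphi\in\ell^2_\eta$ solves $(H_+-E)\varphi=0$, Step~1 justifies
$\langle\varphi,h\rangle=\langle(H_+-E)\varphi,\psi\rangle=0$. The spaces $\ell^2_{\pm\eta}$ are
dual to each other, so Step~2 gives $h=(H_+-E)\xi$ for some $\xi\in\ell^2_{-\eta}$. Then
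$\psi-\xi$ is a solution that lies in $\ell^2_\eta$ but not in $\ell^2_{-\eta}$, contradicting
Step~1.
\end{proof}

Repeating the defect at a suitable spacing now destroys a channel. The averaging in Step~3 below
is a version of Herman's argument \cite{He,AB}.

\begin{lemma}\label{lem:reduce}
Let $m>0$ and let $t\neq0$ be sufficiently small. There is a multiple $q$ of $p$ such that all
$q$-periodic potentials close enough to $W+t\one_{q\Z}$ are confining and have fewer than $m$
channels.
\end{lemma}

\begin{proof}
Confinement is clear for small $t$. Let $q=Np$ with $N$ large. For a $q$-periodic $v:\Z\to\R$ put
$|v|_1=\sum_{\alpha=0}^{q-1}|v(\alpha)|$ and $V_v=\sum_\alpha v(\alpha)\cN_\alpha$.

\smallskip\noindent\emph{Step 1: a monodromy matrix.}
Let $a=-\lfloor q/2\rfloor$ and $\chi=\one_{a\leqslant x_1<a+q}$. Define
\[
 G_0:=G^+\one_{x_1\geqslant a}+G^-\one_{x_1<a},\qquad
 G_0(\x,\y)=R(\x,\y)+\bigl(\one_{a\leqslant y_1<x_1}-\one_{x_1\leqslant y_1<a}\bigr)D(\x,\y).
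\]
We work in the Banach space with norm $\sup_\x2^{-|x_1|/q}|\varphi(\x)|$. If $y_1$ is restricted
to any $q$ consecutive sites, periodicity gives
\[
 \sum_\y e^{-\kappa\diam\y}|V_v(\y)|\leqslant|v|_1\sum_{\y\ni0}e^{-\kappa\diam\y}\leqslant C|v|_1 .
\]
Together with \eqref{eq:decay} and a geometric sum over such windows, this yields
$\|G_0V_v\|\leqslant C|v|_1$, uniformly in large $N$. For $C|v|_1\leqslant1/2$ we may thus define
a linear map of $\mathcal B$, continuous in $v$, by
\[
 M_N(v):=1-D\chi V_v(1+G_0V_v)^{-1}.
\]
In the basis $(\psi_j)$, the translation $\tau$ acts on $\mathcal B$ as
$Z:=\operatorname{diag}(e^{i\theta_j})$.

Let $\varphi$ be a Bloch wave for the potential $W+v$ at energy $E$, with
$\tau^N\varphi=z\varphi$ and $|z|=1$. Then $\psi:=(1+G_0V_v)\varphi$ solves $(H-E)\psi=0$. So
$\psi\in\mathcal B$ by Lemma~\ref{lem:floquet}, and $\psi$ determines $\varphi$. Translating the
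point $a$ by $q$ gives $\tau^{-N}G_0\tau^N=G_0-D\chi$. Hence
\[
 z\psi=(1+G_0V_v)\tau^N\varphi=\tau^N(\psi-D\chi V_v\varphi)=Z^NM_N(v)\psi .
\]
It follows that $m(W+v)$ is at most the number of eigenvalues of $Z^NM_N(v)$ on the unit circle,
counted with multiplicity. By continuity in $v$, it suffices to find a large $N$ for which
$Z^NM_N(t\one_{q\Z})$ has an eigenvalue off the unit circle.

\smallskip\noindent\emph{Step 2: $M_N(t\one_{q\Z})\to M(t)$ as $N\to\infty$.}
Let $v=t\one_{q\Z}$. On the support of $\chi$, the function $V_v$ differs from $t\cN_0$ only at
configurations of diameter at least $q/2$. By \eqref{eq:decay}, these contribute
$O(e^{-\kappa q/4})$ to sums against $\psi_j$ or $D$. Dominated convergence and induction on $l$
show that $(G_0V_v)^l\psi_{j'}\to(tG^+\cN_0)^l\psi_{j'}$ pointwise, and that
\[
 \langle\psi_j,\chi V_v(G_0V_v)^l\psi_{j'}\rangle\to t^{l+1}\langle v_j,B^lv_{j'}\rangle .
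\]
The left side is bounded by $C2^{-l}$, so the Neumann series may be summed in the limit.

\smallskip\noindent\emph{Step 3: averaging over $N$.}
Suppose that for all large $N$ the spectrum of $Z^NM_N(t\one_{q\Z})$ lies on the unit circle. Let
$\mathcal I_+=\{j:\sigma_j=1\}$, and let $Y^\wedge$ denote the exterior power of order
$|\mathcal I_+|$ of a matrix $Y$. With $M=M(t)$, Step~2 gives for each $l\geqslant1$
\begin{equation}\label{eq:trace}
 \limsup_{N\to\infty}\bigl|\tr\bigl[((Z^NM)^\wedge)^l\bigr]\bigr|\leqslant2^m .
\end{equation}
The matrix $Z^\wedge$ is diagonal with entries $e^{i\theta_{\mathcal I}}$, where
$|\mathcal I|=|\mathcal I_+|$ and $\theta_{\mathcal I}=\sum_{j\in\mathcal I}\theta_j$. The trace
therefore equals
\[
 \sum_{\mathcal I_1,\dots,\mathcal I_l}e^{iN(\theta_{\mathcal I_1}+\dots+\theta_{\mathcal I_l})}\,
 M^\wedge_{\mathcal I_1\mathcal I_2}\cdots M^\wedge_{\mathcal I_l\mathcal I_1}.
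\]
Multiply by $e^{-iNl\theta_{\mathcal I_+}}$ and take the Ces\`aro mean in $N$. We have
$\theta_{\mathcal I_+}-\theta_{\mathcal I}=\sum_{j\in\mathcal I\triangle\mathcal I_+}\sigma_j\theta_j$,
so by \textbf{R2} only the term $\mathcal I_1=\dots=\mathcal I_l=\mathcal I_+$ survives. Thus
\eqref{eq:trace} gives $|\det M_{++}|^l\leqslant2^m$ for every $l$. But \eqref{eq:flux} and
Lemma~\ref{lem:reflect} give $|\det M_{++}|>1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Admissible regular potentials exist by Lemmas~\ref{lem:conf} and~\ref{lem:generic}. Among all of
them, of any period, choose $W$ with the fewest channels, and suppose $m(W)>0$. The support of
$\nu_0$ has no isolated points, so there are arbitrarily small $t\neq0$ with
$W(0)+t\in\supp\nu_0$. For such $t$ the potential $W+t\one_{q\Z}$ of Lemma~\ref{lem:reduce} is
admissible. Lemma~\ref{lem:generic} then provides an admissible regular potential with fewer
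channels than $W$. This contradiction shows that $m(W)=0$, that is, $E\notin\sigma(H(W))$.
\end{proof}

\section{Decay of fractional moments}\label{sec:FM}

We can now carry out the induction on the energy.

\begin{theorem}\label{thm:FM}
$\FM(E_0)$ holds for every $E_0\in\R$.
\end{theorem}

Since $H_\Lambda\geqslant0$, Lemma~\ref{lem:CT} gives $\FM(-1)$. For the rest of this section we
take $E_0>-1$, assume $\FM(E_0-\gamma)$ and fix a class $\mathcal L=\mathcal L(\mathcal M,P)$.
Only energies $E\in[-1,E_0]$ need to be considered. The gaps of Section~\ref{sec:gap} enter
through the following lemma, which gives no rate.

\begin{lemma}\label{lem:barrier}
Fix $n$ and $r_1$. Then $\E|G_\Lambda(\x,\y;E)|^{1/4}\to0$ as $y_1-x_n\to\infty$. The convergence
is uniform over laws in $\mathcal L$, finite $\Lambda$, $E\in[-1,E_0]$, and
$\x,\y\in\cX_\Lambda^n$ with $\diam\x\leqslant r_1$.
\end{lemma}

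\begin{proof}
By compactness it is enough to treat $E$ in a neighborhood of a given $E_*\in[-1,E_0]$. We may
assume $[x_n,y_1]\cap\Z\subset\Lambda$, since otherwise the Green function vanishes. Strictly
between $x_n$ and $y_1$ there is a stretch of at least $(y_1-x_n-1)/P$ sites on which the law
agrees with one of finitely many periodic laws. For each of these, Theorem~\ref{thm:gap} provides
an admissible periodic $W$ with $\dist(E_*,\sigma(H(W)))\geqslant3\delta$, for a common
$\delta>0$. Let $|E-E_*|\leqslant\delta$.

\smallskip\noindent\emph{Step 1: conditioning on a barrier.}
Fix $\ell$ and place disjoint blocks $B_1,\dots,B_N$ of $2\ell+1$ sites in the stretch, where
$N\to\infty$ as $y_1-x_n\to\infty$. The events
\[
 \Omega_i:=\{|\omega_\alpha-W(\alpha)|\leqslant\delta/n\text{ for all }\alpha\in B_i\}
\]
are independent and have probability at least some $p_\ell>0$. The random variable
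$N^{-1}\sum_i\one_{\Omega_i}/\PP(\Omega_i)$ has mean one and variance at most $(Np_\ell)^{-1}$.
By Cauchy--Schwarz and \eqref{eq:apriori},
\[
 \E|G_\Lambda(\x,\y)|^{1/4}\leqslant
 \max_i\E\bigl[|G_\Lambda(\x,\y)|^{1/4}\,\big|\,\Omega_i\bigr]+C(Np_\ell)^{-1/2}.
\]
It remains to bound the conditional expectations by $Ce^{-c\ell}$. All the conditioned laws
belong to a single class, which does not depend on $\ell$, $N$ or $i$. So
Theorem~\ref{thm:split} and \eqref{eq:apriori} apply to them with uniform constants.

\smallskip\noindent\emph{Step 2: crossing the barrier.}
Let $B_i=[b-\ell,b+\ell]\cap\Z$ and write $\E'$ for the conditional expectation. Using
\eqref{eq:GRE} with $\Lambda'=\Lambda\cap(-\infty,b)$, we get
\[
 \E'|G_\Lambda(\x,\y)|^{1/4}\leqslant\sum_{\bu:\,u_n=b-1}
 \bigl(\E'|G_{\Lambda'}(\x,\bu)|^{1/2}\bigr)^{1/2}\bigl(\E'|G_\Lambda(\bu',\y)|^{1/2}\bigr)^{1/2},
\]
where $\bu'$ is $\bu$ with its last particle moved to $b$. Since
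$d_\infty(\x,\bu)\geqslant(\diam\bu-r_1)/2$, Theorem~\ref{thm:split} shows that the first factors
have a uniformly bounded sum. If $\diam\bu'>\ell/2$, the same theorem bounds the second factor by
$Ce^{-c\ell}$.

Let $\diam\bu'\leqslant\ell/2$, so that $\bu'$ lies deep inside $B_i$. Let $H^\sharp$ be the
Hamiltonian on $\Z$ with potential $\omega$ on $B_i$ and $W$ elsewhere. On $\Omega_i$ we have
$\dist(E,\sigma(H^\sharp))\geqslant\delta$. Let $\varphi$ be the restriction of
$(H^\sharp-E)^{-1}\delta_{\bu'}$ to configurations in $B_i$, extended by zero. Then
$(H_\Lambda-E)\varphi=\delta_{\bu'}+h$. The error $h$ is supported on at most $(2\ell+3)^n$
configurations, each with a particle within distance one of an endpoint of $B_i$. By
\eqref{eq:CTstd}, $|h|\leqslant Ce^{-c\ell}$. Since $\varphi(\y)=0$,
\[
 G_\Lambda(\y,\bu')=-\sum_\w G_\Lambda(\y,\w)h(\w).
\]
By \eqref{eq:apriori}, the second factor is at most $Ce^{-c\ell}$ in this case too.
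\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FM}]
For $a\in\Z$ and $L\in\N$ let
\[
 X(a,L):=\{\x:a\in\x,\ \diam\x\leqslant L/2\},\qquad Y(a,L):=\{\y:\y\cap\{a-L,a+L\}\neq\emptyset\}.
\]
Any $\x\in X(a,L)$ and $\y\in Y(a,L)$ satisfy $d_\infty(\x,\y)\geqslant L/2$. With $\|\cdot\|_2$
the Hilbert--Schmidt norm, put
\[
 \beta_n(L):=\sup\E\bigl\|\one_{X(a,L)}G_\Lambda(E)\one_{Y(a,L)}\bigr\|_2^s .
\]
The supremum is over laws in $\mathcal L$, $a\in\Z$, $\Lambda\subset[a-L,a+L]$ and
$E\in[-1,E_0]$. The exponent $s\in(0,1/4]$ will be chosen in Step~2.

\smallskip\noindent\emph{Step 1: doubling.}
We claim that there is $K\in\N$, independent of $n$ and $s$, and there are $C_0\geqslant1$ and
$c>0$, independent of $n$, such that
\begin{equation}\label{eq:double}
 \beta_n(2L+2)\leqslant C_0\beta_n(L)^2+e^{-cL}\qquad(L\geqslant Kn).
\end{equation}
Consider the matrix that defines $\beta_n(2L+2)$, and first keep only the entries for which $\x$
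or $\y$ has diameter larger than $L/2$. By Theorem~\ref{thm:split} and \eqref{eq:count}, this
part satisfies
\[
 \E\|\cdot\|_2^{1/2}\leqslant\binom{4L+5}{n}^2C^ne^{-\mu L/2}\leqslant e^{-\mu L/8}
 \qquad(L\geqslant Kn)
\]
if $K$ is large. By Jensen's inequality, its $s$-th moment is at most $e^{-s\mu L/4}$.

The other entries form the two blocks $\one_{X(a,L)}G_\Lambda\one_{X(b,L)}$ with
$b=a\pm(2L+2)$. Put $\Lambda_a=\Lambda\cap[a-L,a+L]$, and define $\Lambda_b$ likewise. Applying
\eqref{eq:GRE} on both sides gives
\[
 \one_{X(a,L)}G_\Lambda\one_{X(b,L)}=\sum_{\alpha,\alpha'}
 \bigl(\one_{X(a,L)}G_{\Lambda_a}\one_{Y(a,L)}\bigr)\,T_\alpha\,\cN_\alpha G_\Lambda\cN_{\alpha'}\,
 \widetilde T_{\alpha'}^{\,*}\,\bigl(\one_{Y(b,L)}G_{\Lambda_b}\one_{X(b,L)}\bigr).
\]
Here $\alpha\in\Lambda\cap\{a\pm(L+1)\}$ and $\alpha'\in\Lambda\cap\{b\pm(L+1)\}$. The
deterministic contractions $T_\alpha$ and $\widetilde T_{\alpha'}$ move a particle from these
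sites into $\Lambda_a$ and $\Lambda_b$, respectively. The two outer factors are independent of
each other and of $\omega_\alpha,\omega_{\alpha'}$. Averaging first over these variables with
Lemma~\ref{lem:apriori} proves \eqref{eq:double}.

\smallskip\noindent\emph{Step 2: the initial scale for large $n$.}
Let $L=Kn$ and $\Omega=\{\inf\sigma(H_\Lambda)<E_0+1\}$. Outside $\Omega$, Lemma~\ref{lem:CT}
bounds the norm in the definition of $\beta_n(L)$ by $C\binom{2L+1}{n}e^{-\kappa L/2}$. After
enlarging $K$, this is at most $e^{-\kappa L/4}$ by \eqref{eq:count}. Now $K$ is fixed.
Lemma~\ref{lem:largen} gives $\PP(\Omega)\leqslant Ce^{-c_1n}$, and \eqref{eq:apriori} gives
$\E\|\cdot\|_2^{1/2}\leqslant C_1^n$, with constants independent of $s$. By H\"older's
inequality,
\[
 \beta_n(Kn)\leqslant e^{-s\kappa Kn/4}+C_1^{2sn}\,(Ce^{-c_1n})^{1/2}.
\]
We fix $s$ so small that this implies $\beta_n(Kn)\leqslant Ce^{-c_2n}$ with $c_2>0$.

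\smallskip\noindent\emph{Step 3: the initial scale for fixed $n$.}
We claim that $\beta_n(L)\to0$ as $L\to\infty$. Bound $\|\cdot\|_2^s$ by the sum of the $s$-th
powers of the entries. There are at most $C(j+1)^{2n}$ pairs $(\x,\y)$ with
$\max\{\diam\x,\diam\y\}=j$. Since $j\leqslant2L$, Theorem~\ref{thm:split} bounds the
contribution of each by $Ce^{-cj}$, uniformly in $L$. For fixed $j$, the contributions tend to
zero uniformly by Lemma~\ref{lem:barrier}. The claim follows by dominated convergence.

\smallskip\noindent\emph{Step 4: iteration.}
Suppose that $L_0\geqslant Kn$ and $\mu>0$ satisfy
\begin{equation}\label{eq:start}
 C_0\beta_n(L_0)\leqslant\tfrac12e^{-\mu(L_0+2)},\qquad
 C_0e^{-cL}\leqslant\tfrac14e^{-2\mu(L+2)}\quad(L\geqslant L_0).
\end{equation}
Put $L_{j+1}=2L_j+2$. Then \eqref{eq:double} gives
$C_0\beta_n(L_j)\leqslant\frac12e^{-\mu(L_j+2)}$ for all $j$, by induction. By Step~2,
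\eqref{eq:start} holds for all $n\geqslant n_0$ with $L_0=Kn$ and a common $\mu$. For each of the
finitely many $n<n_0$, it holds by Step~3 if $L_0$ is chosen large and then $\mu$ small. Hence
there are $\mu>0$ and $K'$ such that for every $n$ some $L_0\leqslant K'n$ satisfies
$\beta_n(L_j)\leqslant e^{-\mu L_j}$ for all $j$.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $\Lambda$, $\x$, $\y$ be arbitrary and $\rho=d_\infty(\x,\y)$. If $\rho<2L_0$, then
\eqref{eq:apriori} suffices. Otherwise let $L$ be the largest $L_j\leqslant\rho/2$, so that
$L>\rho/4-1$. If $\diam\x>L/2$, Theorem~\ref{thm:split} applies. If not, then $\x\in X(x_1,L)$,
and $\y$ is not contained in $\Lambda'=\Lambda\cap[x_1-L,x_1+L]$. Now \eqref{eq:GRE},
Cauchy--Schwarz and \eqref{eq:apriori} give
\[
 \E|G_\Lambda(\x,\y)|^{s/2}\leqslant Cn\binom{2L+1}{n}\beta_n(L)^{1/2}\leqslant C^ne^{-\mu L/4}.
\]
This proves $\FM(E_0)$, and the theorem follows by induction in steps of $\gamma$.
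\end{proof}

\section{From the Green function to eigenfunction correlators}\label{sec:EC}

We return to the setting of Theorem~\ref{thm:main}, put $E_0=\sup I$, and abbreviate
$Q(\x,\y)=Q^{(n)}_\Lambda(\x,\y,I)$. Configurations with few clusters are treated by comparing
the spectra of two boxes, as in multiscale analysis. The passage from fixed to variable energy
follows the idea of \cite{ETV}.

\begin{lemma}\label{lem:few}
There are $C,\mu\in(0,\infty)$ such that
$\E\,Q(\x,\y)\leqslant C^ne^{-\mu d_\infty(\x,\y)}$ for all $n$, $\Lambda$ and $\x,\y\in\cC_k$.
\end{lemma}

\begin{proof}
Since $Q\leqslant1$, we may assume $\rho:=d_\infty(\x,\y)\geqslant Kn$ with a large constant $K$.
By symmetry, let $y_j=x_j+\rho$ for some $j$. Put $r=\lfloor\rho/(16k)\rfloor$. The set
$[\x]_r\cup[\y]_r$ has at most $2n+4kr<\rho$ sites, so it misses some site $a\in[x_j,y_j]$. To the
left of $a$, the configuration $\x$ has at least $j$ particles and $\y$ has at most $j-1$.

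Let $H_\x$ be the restriction of $H_{\Lambda\cap[\x]_r}$ to the sector of $\x$, and define
$H_\y$ likewise. Both have size at most $\dd=\binom{n+2kr}{n}$. Adding $t$ to the potential at
all sites left of $a$ shifts $H_\x\otimes1-1\otimes H_\y$ by a nonzero integer multiple of $t$.
Take $\mu$ from $\FM(E_0)$ and put $\delta=e^{-\mu r/8}\leqslant1/2$. By Lemma~\ref{lem:wegner},
Theorem~\ref{thm:FM} and Markov's inequality, the following hold outside an event of probability
at most $C\rho\,\dd^4\delta+C^n\dd\,\delta^4$:
\begin{enumerate}[label=(\alph*)]
\item $\dist(\sigma(H_\x),\sigma(H_\y))>2\delta$;
\item $\int_{-1}^{E_0}|G_{\Lambda\cap[\x]_r}(\x,\bu;E)|^{1/2}\,dE\leqslant\delta^4$ whenever
$d_\infty(\x,\bu)\geqslant r$, and the same with $\y$ in place of $\x$.
\end{enumerate}
By (a), every eigenvalue $E\in I$ of $H_\Lambda$ is at distance at least $\delta$ from
$\sigma(H_\x)$ or from $\sigma(H_\y)$. In the first case, (b), Lemma~\ref{lem:energy} and
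\eqref{eq:GRE} give
\[
 |\Phi_E(\x)|\leqslant3\delta\sum_{(\bu,\bu')}|\Phi_E(\bu')| .
\]
The sum has at most $2n\dd$ terms and its range does not depend on $E$. The second case is
analogous. Summing over $E$ and using $Q\leqslant1$, we find $Q(\x,\y)\leqslant12n\dd\,\delta$.
Now take expectations and use \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:Htilde}, an eigenfunction with $E\in I$ satisfies
$\Phi_E=k\gamma\,\widetilde G\one_{\cC_k}\Phi_E$. Lemma~\ref{lem:CT} thus gives, for every set
$S$ of configurations,
\begin{equation}\label{eq:lift}
 \|\one_S\Phi_E\|\leqslant C\sum_{\w\in\cC_k}e^{-\kappa d(S,\w)}|\Phi_E(\w)| .
\end{equation}
We apply this with $S=\{\x\}$ and $S=\{\y\}$. By Lemma~\ref{lem:few} and \eqref{eq:count},
\[
 \E\,Q(\x,\y)\leqslant C^n\sum_{\w,\w'\in\cC_k}
 e^{-\kappa d(\x,\w)-\mu d_\infty(\w,\w')-\kappa d(\w',\y)}
 \leqslant C_1^n\,e^{-\mu_1\overline d_k(\x,\y)},
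\]
where $\mu_1=\min\{\mu,\kappa/2\}$. On the other hand $Q(\x,\y)\leqslant Q(\x,\x)^{1/2}$, so
Lemma~\ref{lem:largen} gives $\E\,Q(\x,\y)\leqslant Ce^{-cn}$. Multiply the first bound to the
power $\vartheta$ by the second to the power $1-\vartheta$. For $\vartheta>0$ so small that
$\vartheta\log C_1<(1-\vartheta)c$, this yields \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:XXZ}]
The supremum is at most $\sum_{n\geqslant1}\sum_{E\in I}\|\cN_a\Phi_E\|\,\|\Pi_{a,r}\Phi_E\|$. For
each $n$, write $\cN_a=\one_S$ and $\Pi_{a,r}=\one_{S'}$. By \eqref{eq:lift} and
\eqref{eq:main}, the expectation is at most
\[
 C\sum_{n\geqslant1}e^{-\mu n}\sum_{\w,\w'\in\cC_k}
 e^{-\kappa d(S,\w)-\mu d_\infty(\w,\w')-\kappa d(\w',S')} .
\]
The three distances in the exponent add up to at least $d_\infty(S,S')>r$. A configuration is
determined by the endpoints of its clusters, so $|\cC_k|\leqslant(|\Lambda|+1)^{2k}$. The claim
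follows.
\end{proof}

\appendix

\section{Averaging estimates}

The first lemma is a Hilbert--Schmidt version of \cite[Theorem~2.1]{AW09}. It rests on the
following case of \cite[Lemma~3.1]{AENSS}: there is an absolute constant $C_W$ such that for
every Hermitian matrix $Y$, all matrices $S,T$ of matching sizes and all $t>0$,
\begin{equation}\label{eq:weak}
 \bigl|\{\xi\in\R:\|S(Y-\xi)^{-1}T\|_2>t\}\bigr|\leqslant C_W\|S\|_2\|T\|_2/t .
\end{equation}

\begin{lemma}\label{lem:apriori}
Fix a class and $s\in(0,1)$. Let $\Lambda$ be finite and $\alpha,\alpha'\in\Lambda$, and let
$S,T$ be matrices that do not depend on $\omega_\alpha,\omega_{\alpha'}$. The average over these
variables satisfies
\[
 \E_{\alpha,\alpha'}\|S\,\cN_\alpha G_\Lambda(E)\cN_{\alpha'}T\|_2^s\leqslant C_s\|S\|_2^s\|T\|_2^s ,
\]
with $C_s$ independent of $n$, $\Lambda$ and $E\in\R$.
\end{lemma}

\begin{proof}
If $\alpha\neq\alpha'$, put $\Theta=(\cN_\alpha+\cN_{\alpha'})^{1/2}$ and substitute
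$\omega_\alpha=\xi+\xi'$, $\omega_{\alpha'}=\xi-\xi'$. If $\alpha=\alpha'$, put
$\Theta=\cN_\alpha$ and $\xi=\omega_\alpha$. With all other variables fixed,
$H_\Lambda=H'+\xi\Theta^2$. Pick $\xi_0$ at which $H_\Lambda-E$ is invertible, and let $\Gamma$
be the value of $\Theta G_\Lambda\Theta$ there. Then
$\Theta G_\Lambda\Theta=\Gamma(1+(\xi-\xi_0)\Gamma)^{-1}$. This vanishes on $\ker\Gamma$ and
equals $(\Gamma^{-1}-\xi_0+\xi)^{-1}$ on the range of $\Gamma$. Both $\cN_\alpha$ and
$\cN_{\alpha'}$ are products of $\Theta$ with a diagonal contraction. So \eqref{eq:weak} applies
to the integral over $\xi$. The density of $\xi$, or of $(\xi,\xi')$, is bounded and has bounded
support, which gives the claim.
\end{proof}

The next lemma is a Wegner estimate that requires no monotonicity in the individual variables.

\begin{lemma}\label{lem:wegner}
Let $Y=Y_0+\sum_{\alpha\in S}\omega_\alpha Y_\alpha$ with Hermitian matrices $Y_0,Y_\alpha$ of
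size $\dd$. Suppose that $\sum_{\alpha\in S}Y_\alpha$ is $l$ times the identity, with
$|l|\geqslant1$. If the $\omega_\alpha$ are independent with densities bounded by $\varrho_0$,
then
\[
 \PP\bigl(\dist(0,\sigma(Y))\leqslant\varepsilon\bigr)\leqslant2\varrho_0|S|\dd^2\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $e(\omega)$ be one of the ordered eigenvalues. It is Lipschitz, and it changes by $lt$ when
$t$ is added to all variables. Hence $\sum_\alpha|\partial_\alpha e|\geqslant1$ almost
everywhere. Fix all variables except $\omega_\alpha$. For all but finitely many $E$, the
determinant of $Y-E$ is a nonzero polynomial in $\omega_\alpha$ of degree at most $\dd$. So $e$
takes almost every value at most $\dd$ times, and the area formula gives
$\int\one_{|e|\leqslant\varepsilon}|\partial_\alpha e|\,d\omega_\alpha\leqslant2\varepsilon\dd$.
Summing over $\alpha$ and over the eigenvalues proves the lemma.
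\end{proof}

\begin{lemma}\label{lem:energy}
Let $G(\x,\y;E)$ be an entry of the resolvent of a Hermitian matrix $Y$, and let
$0<\delta\leqslant1/2$. If $\dist(E,\sigma(Y))\geqslant\delta$ and
$\int_{E-1}^E|G(\x,\y;E')|^{1/2}dE'\leqslant\delta^4$, then $|G(\x,\y;E)|\leqslant3\delta$.
\end{lemma}

\begin{proof}
Some $E'\in[E-\delta^3,E]$ satisfies $|G(\x,\y;E')|\leqslant\delta^2$. Its distance to
$\sigma(Y)$ is at least $\delta/2$. By the resolvent identity,
$|G(\x,\y;E)-G(\x,\y;E')|\leqslant\delta^3\cdot\delta^{-1}\cdot2\delta^{-1}=2\delta$.
\end{proof}

\section{Large particle numbers}

States with many particles rarely have bounded energy. The first bound below is a standard large
deviation estimate; see \cite{BW,EK1}. The second is \cite[Lemma~1.2]{BW}, whose semigroup proof
we recall since we also allow $g\leqslant1$.

\begin{lemma}\label{lem:largen}
Fix a class and $E_1\geqslant0$. There are $C,c\in(0,\infty)$ such that for all laws in the
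class, all $n$, finite $\Lambda$ and $\x\in\cX^n_\Lambda$,
\[
 \PP\bigl(\inf\sigma(H_\Lambda)\leqslant E_1\bigr)\leqslant C(|\Lambda|+1)^{2E_1/\gamma}e^{-cn},
 \qquad\E\bigl[Q^{(n)}_\Lambda(\x,\x,[0,E_1])\bigr]\leqslant Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Put $V'=V-n\omega_-$. The particles occupy distinct sites and $\omega_\alpha>\omega_-$ almost
surely. Hence $\E\,e^{-V'(\y)}\leqslant e^{-cn}$ for every $\y$, with $c>0$ depending only on the
class.

By \eqref{eq:threshold}, if $\inf\sigma(H_\Lambda)\leqslant E_1$, then some $\y$ has
$U(\y)\leqslant E_1/\gamma$ and $V'(\y)\leqslant E_1$. A union bound and Markov's inequality give
the first estimate.

The correlator is at most $e^{E_1}\langle\delta_\x,e^{-H_\Lambda}\delta_\x\rangle$. By the
Feynman--Kac formula, this matrix element is the integral of $\exp(-\int_0^1V'(\y(t))\,dt)$
against a positive deterministic measure on paths. Its total mass is
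$\langle\delta_\x,e^{-(H_\Lambda-V')}\delta_\x\rangle$, which is at most one by
\eqref{eq:threshold}. Jensen's inequality in $t$ bounds the expectation of the integrand by
$e^{-cn}$.
\end{proof}

\end{document}
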